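# The exact Wasserstein contraction rate of a diffusion, and contracting diffusions on simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** D. Wu recently gave a sufficient condition for $W_2$ contraction of a diffusion on a Riemannian manifold, using infinitesimal rotations of the driving noise. We prove a condition that is necessary and sufficient for $W_p$ contraction at a given rate, for every $1\le p\le\infty$. It needs no ellipticity, growth or non-explosion assumption. We then show that the condition holds with a positive rate, for all $p$ at once, for some metric and diffusion on every closed simply connected manifold of dimension other than four. To do so, we prove that all these manifolds admit positive Bakry–Émery Ricci curvature.

## 1. Results

Let $(M,g)$ be a smooth, complete, connected Riemannian manifold with distance $d$. Consider the diffusion with generator

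$$L_t\phi=\langle b,\nabla\phi\rangle+\tfrac12\sum_{i=1}^m\operatorname{Hess}\phi(\sigma_i,\sigma_i).$$

We assume only that the vector fields $b,\sigma_i$ and their first space derivatives are continuous on $[0,\infty)\times M$. The Stratonovich equation $dX=f_0\,dt+\sum\sigma_i\circ dB^i$ corresponds to $b=f_0+\frac12\sum\nabla_{\sigma_i}\sigma_i$. We write $P_{r,t}$ for the transition kernels. Wasserstein distances may be infinite, and $W_\infty=\sup_pW_p$.

View $\sigma$ as a linear map $\mathbb R^m\to T_xM$. For a unit vector $v\in T_xM$ and $\Omega\in\mathfrak{so}(m)$, let $\eta_i$ be the columns of $\eta=\nabla_v\sigma+\sigma\Omega$, and put

$$\kappa_p(t,v;\Omega)=-\langle\nabla_vb,v\rangle+\tfrac12\sum_i\Big(R(\sigma_i,v,v,\sigma_i)-|\eta_i|^2-(p-2)\langle\eta_i,v\rangle^2\Big).$$

For $1\le p<\infty$, define $\kappa_p(t,v)=\max_\Omega\kappa_p(t,v;\Omega)$. This is a least-squares problem, so the maximum exists. It is nonincreasing in $p$, and we put $\kappa_\infty=\inf_p\kappa_p$.

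### Previous results

Wu [Wu, Theorem 4] proves $W_2$ contraction when $\kappa_2(t,v;\Omega_x(v))\ge\lambda>0$ for some $\Omega_x$ linear in $v$. His proof uses non-explosion and a smooth family of rotations. On $\mathbb R^n$, with globally Lipschitz coefficients, he also gives Lyapunov criteria: for $1\le p\le2$ without rotations, and for $p=2$ with rotations [Wu, Theorems 1 and 3].

Sharp results were known in the following cases.

- For $L=\frac12(\Delta-\nabla f\cdot\nabla)$, the optimal rate is the infimum of $\frac12\operatorname{Ric}_f$, where $\operatorname{Ric}_f=\operatorname{Ric}+\operatorname{Hess}f$ (see [RS, Wa]).
- Constant $\sigma$ on $\mathbb R^n$ is treated by Monmarché [M1, M2].
- For $p=2$, Baudoin [Ba] proves equivalence with a generalized $\Gamma_2$ condition. He treats smooth autonomous hypoelliptic operators on $\mathbb R^n$ that have a suitable proper Lyapunov function.
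- For $p=1$ and elliptic $L$, Veysseire [Ve] computes the infinitesimal coarse Ricci curvature, which is $\kappa_1$.

### New results

**Theorem 1 (exact rate).** *Let $1\le p\le\infty$ and $\lambda\in\mathbb R$. The following are equivalent.*

*(a) $\kappa_p(t,v)\ge\lambda$ for all $t$ and all unit vectors $v$.*

*(b) The diffusion does not explode, and for all $r\le t$ and all probability measures $\mu,\nu$,*

$$W_p(\mu P_{r,t},\nu P_{r,t})\le e^{-\lambda(t-r)}W_p(\mu,\nu).$$

For $p=2$, the maximizer $\Omega$ of least norm is linear in $v$. Hence Wu's condition, with $\Omega$ chosen pointwise in $(t,x)$, is also necessary.

Sufficiency follows from a more general criterion. In a chart, put $\tilde b=b-\frac12\sum\Gamma(\sigma_i,\sigma_i)$ and $G=\partial_v\sigma+\sigma\Omega$, where $\Gamma$ denotes the Christoffel symbols and $\partial_v$ is the derivative in $x$ in the direction $v$. For a function $V(t,v)$ on $[0,\infty)\times TM$, Wu's operator is

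$$\mathcal A_\Omega V=\partial_tV+DV[(\tilde b,\partial_v\tilde b)]+\tfrac12\sum_iD^2V[(\sigma_i,G_i),(\sigma_i,G_i)].$$

By (1) below, it does not depend on the chart.

**Theorem 2 (Lyapunov criterion).** *Let $1\le p<\infty$ and $\lambda\in\mathbb R$. Let $V$ be $C^{1,2}$ off the zero section, with $c_1|v|^p\le V\le c_2|v|^p$ and $c_1>0$. Suppose that*

$$\mathcal A_{\Omega(t,v)}V\le-p\lambda V\qquad(v\ne0)$$

*for some choice of $\Omega(t,v)\in\mathfrak{so}(m)$ such that $|\Omega(t,v)|/|v|$ is bounded over compact sets of $(t,x)$. Then the diffusion does not explode, and*

$$W_p(\mu P_{r,t},\nu P_{r,t})\le(c_2/c_1)^{1/p}e^{-\lambda(t-r)}W_p(\mu,\nu).$$

For time-continuous coefficients, this extends Wu's Euclidean criteria to all $p$ and all complete manifolds. It removes the global Lipschitz hypothesis, and $\Omega$ need be neither linear nor continuous.

Wu applies his criterion to noise-assisted stabilization on $S^2$. This raises the question of which closed manifolds carry a contracting diffusion at all.

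**Theorem 3 (existence).** *Let $M$ be a closed connected manifold of dimension $n\ge2$.*

*(i) If some metric and diffusion on $M$ satisfy $\kappa_p\ge\lambda>0$ for some $p$, then $\pi_1(M)$ is finite.*

*(ii) If $M$ is simply connected and $n\ne4$, then $M$ admits a metric $g$ and a function $f$ with $\operatorname{Ric}_f>0$. Moreover, for every smooth positive probability density $\pi$ on $M$, there are a metric and a $\pi$-reversible elliptic diffusion that satisfy Theorem 1(b) with $\lambda=1$ for all $p\in[1,\infty]$.*

Part (i) is a Myers-type argument, and the main content is (ii). Positive $\operatorname{Ric}_f$ was previously constructed by Reiser and Tripaldi [RT] on simply connected spin 5-manifolds and on certain connected sums and highly connected manifolds. Li [Li] constructed it on homotopy spheres of dimension at least seven. To my knowledge, the general statement is new. By Lott's warped product construction [Lo], it also implies that $M\times S^N$ admits positive Ricci curvature for all large $N$.

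In (ii) the metric depends on $\pi$. We do not settle existence in dimension four or for nontrivial finite fundamental groups.

## 2. Proof of Theorem 2

We couple geodesic random walks, as Kuwada [Ku] does for Brownian motion. Each step moves a whole curve, in the spirit of [ACT], so the cut locus plays no role. By shifting time, it suffices to work on an interval $[0,T]$.

### 2.1 The random walk

Let $\xi$ be uniform on the sphere of radius $\sqrt m$ in $\mathbb R^m$. It has mean zero and identity covariance, and its law is $O(m)$-invariant. For $h>0$ and $v\in T_xM$, set

$$\Phi(t,x,\xi)=\exp_x(\sqrt h\,\sigma\xi+hb),\qquad\Psi(t,v,\Omega,\xi)=D_x\Phi(v)+D_\xi\Phi(\Omega\xi).$$

Note that $\Psi(t,rv,r\Omega,\xi)=r\Psi(t,v,\Omega,\xi)$. In a chart,

$$\Phi=x+\sqrt h\,\sigma\xi+h\big(b-\tfrac12\Gamma(\sigma\xi,\sigma\xi)\big)+O(h^{3/2}),$$

and this expansion may be differentiated once in $(x,\xi)$. The fibre component of $\Psi$ is therefore

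$$v+\sqrt h\,G\xi+h\Big(\partial_v\big[b-\tfrac12\Gamma(\sigma\xi,\sigma\xi)\big]-\Gamma(\sigma\xi,\sigma\Omega\xi)\Big)+O(h^{3/2}).$$

The term $\Gamma(\sigma\xi,\sigma\Omega\xi)$ has mean zero, because $\Gamma$ is symmetric and $\Omega$ is skew. Taylor's formula gives

$$\mathbb EV(t+h,\Psi(t,v,\Omega,\xi))=V(t,v)+h\mathcal A_\Omega V(t,v)+o(h),\tag{1}$$

uniformly on compact sets of $(t,v,\Omega)$ with $v\neq0$.

The vector $\Psi$ is the endpoint of a Jacobi field with initial value $v$ and initial derivative $\sqrt h\,\eta\xi+h\nabla_vb$. In a parallel frame it equals

$$v+\sqrt h\,\eta\xi+h\big(\nabla_vb-\tfrac12R(v,\sigma\xi)\sigma\xi\big)+O(h^{3/2}).$$

Expanding its norm in (1) gives, for every real $a$,

$$\mathcal A_\Omega|v|^a=-a|v|^a\,\kappa_a\big(t,v/|v|;\,\Omega/|v|\big).\tag{2}$$

Take $h=T/N$ and independent copies $\xi_k$ of $\xi$. The walk is $X_{k+1}=\Phi(kh,X_k,\xi_k)$. Its steps are uniformly small on compact sets, and its discrete generator converges to $L_t$ locally uniformly. The martingale problem has a unique solution up to explosion, since the coefficients are locally Lipschitz. By the standard invariance principle [SV, §11.2], the walk converges in law on $[0,T]$ to the diffusion whenever the latter does not explode.

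### 2.2 One step

In the next lemma we allow $V$ to be a minimum of finitely many $C^{1,2}$ functions. The differential inequality then means that, at each point, it holds for one of the functions attaining the minimum.

**Lemma 1.** *Assume the hypotheses of Theorem 2 on $[0,T]$. Fix a compact $K\subset M$ and $0<\delta\le1$. There are continuous functions $D_t$ on $M\times M$ with*

$$c_1d^p\le D_t\le(c_2+2\delta)d^p$$

*such that, for all sufficiently small $h$, all $t\le T-h$ and all $x,y\in K$,*

$$\min_{O\in O(m)}\mathbb E\,D_{t+h}\big(\Phi(t,x,\xi),\Phi(t,y,O\xi)\big)\le e^{(\delta-p\lambda)h}D_t(x,y).$$

*Proof.* Let $K'$ be the closed neighbourhood of $K$ of radius $2((c_2+2)/c_1)^{1/p}\operatorname{diam}K$. It is compact by completeness. Put

$$V_1=V+\delta e^{-Ct}(|v|^{p+1}+|v|^{p-1}).$$

By (2) and the bound on $|\Omega|/|v|$, a large $C\ge0$ gives $\mathcal A_{\Omega(t,v)}V_1\le-p\lambda V_1$ over $[0,T]\times K'$. Define $F(t,0)=0$ and, for $v\ne0$,

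$$F(t,v)^p=\min_{r>0}r^{-p}V_1(t,rv).$$

The added terms force every minimizer to have $|rv|$ in a fixed compact subinterval of $(0,\infty)$. Thus $F$ is continuous and positively homogeneous. It satisfies $c_1|v|^p\le F^p\le(c_2+2\delta)|v|^p$, where the upper bound comes from $r=1/|v|$.

For $v\ne0$ over $K'$, take a minimizer $r$ and put $\Omega=\Omega(t,rv)/r$. Applying (1) at $rv$ gives

$$\mathbb EF(t+h,\Psi(t,v,\Omega,\xi))^p\le r^{-p}\,\mathbb EV_1(t+h,\Psi(t,rv,r\Omega,\xi))<e^{(\delta-p\lambda)h}F(t,v)^p.\tag{3}$$

This holds for all $h$ below a threshold independent of $t$ and $v$. For fixed $t$ and $h$, the inequality between the outer terms persists, with the same $\Omega$, for all vectors near $v$.

Define $D_t(x,y)^{1/p}$ as the infimum of $\int F(t,\gamma')$ over piecewise $C^1$ curves from $x$ to $y$. The stated bounds hold, and the triangle inequality gives continuity.

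If $x=y$, take $O=I$. Otherwise take a nearly minimizing curve $\gamma:[0,1]\to M$ of constant speed $F(t,\gamma')=\ell\le2D_t(x,y)^{1/p}$. It stays in $K'$. By compactness, there is a step function $\Omega(s)$ such that the outer inequality in (3) holds for $(\gamma'(s),\Omega(s))$. Solve $O'=\Omega O$ with $O(0)=I$, and consider the random curve

$$\tilde\gamma(s)=\Phi(t,\gamma(s),O(s)\xi).$$

Its velocity is $\Psi(t,\gamma'(s),\Omega(s),O(s)\xi)$, and $O(s)\xi$ has the law of $\xi$. Jensen's inequality and (3) give

$$\mathbb ED_{t+h}(\tilde\gamma(0),\tilde\gamma(1))\le\int_0^1\mathbb EF(t+h,\tilde\gamma'(s))^p\,ds\le e^{(\delta-p\lambda)h}\ell^p.$$

Now let $\ell^p\downarrow D_t(x,y)$. ∎

Start two walks at $x,y\in K$, and let $\tau$ be the first step at which either is outside $K$. Set $Y_{k+1}=\Phi(kh,Y_k,O_k\xi_k)$. For $k<\tau$, let $O_k$ be a Borel choice of minimizer in Lemma 1 at $(X_k,Y_k)$. Afterwards let $O_k=I$. Given the past, $O_k\xi_k$ is uniform, so $Y$ has the law of the walk started at $y$. By the lemma,

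$$e^{(p\lambda-\delta)kh}D_{kh}(X_k,Y_k),\ \text{stopped at }\tau,\ \text{is a nonnegative supermartingale.}\tag{4}$$

### 2.3 Non-explosion

Fix $o\in M$. Multiply $b$ and $\sigma$ by a smooth function that vanishes at $o$ and equals $1$ outside $B(o,1)$. Choose a smooth $\varphi\ge c_1/2$ that equals $c_1/2$ on $\bar B(o,1)$ and $2c_2$ outside $B(o,2)$.

The function $\min(V,\varphi|v|^p)$ satisfies the hypotheses of Lemma 1 for the modified coefficients, with some $\lambda'\in\mathbb R$. Indeed, where $\varphi|v|^p$ attains the minimum, the base point lies in $\bar B(o,2)$, and $\Omega=0$ works by compactness and homogeneity. Elsewhere the base point is outside $\bar B(o,1)$, where the coefficients are unchanged.

The modified walk started at $o$ stays at $o$. Apply (4) with $y=o$, $\delta=1$ and $K=\bar B(o,R)$. The maximal inequality gives, for small $h$,

$$\mathbb P\big(\max_kd(o,X_k)>R\big)\le C\,d(o,x)^pR^{-p},$$

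with $C$ independent of $R$ and $h$.

This probability is unchanged if we cut off the coefficients outside $\bar B(o,R)$. The invariance principle applies to the cut-off coefficients, and the event is open in path space. So the same bound holds for the modified diffusion. Letting $R\to\infty$ shows that it does not explode before $T$, from any starting point and time.

If the original diffusion exploded, it would stay outside $\bar B(o,1)$ from some rational time until explosion. By the Markov property and local uniqueness, the modified diffusion would then explode with positive probability. Hence the original diffusion does not explode.

### 2.4 Passing to the limit

Return to the original coefficients. For each $j$, take $\delta=1/j$. Choose $K$ large and then $h\le1/j$ small, so that (4) holds and $\mathbb P(\tau\le N)\le1/j$. For every $A>0$,

$$\mathbb E\min\big(d(X_N,Y_N)^p,A\big)\le\frac{c_2+2/j}{c_1}\,e^{(1/j-p\lambda)T}d(x,y)^p+\frac Aj.$$

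The laws of $(X_N,Y_N)$ are tight, and any limit is a coupling of $\delta_xP_{0,T}$ and $\delta_yP_{0,T}$. Letting $j\to\infty$ and then $A\to\infty$ proves the estimate for Dirac masses. The general case follows from the convexity of $W_p^p$ under mixtures [Vi, Theorem 4.8]. ∎

## 3. Proof of Theorem 1

Assume first that $p<\infty$.

**(a) implies (b).** Let $\lambda'<\lambda$. For fixed $\Omega$, the condition $\kappa_p(t,v;\Omega)>\lambda'$ is open in $(t,v)$. Using a locally finite cover, we can therefore satisfy it with a locally bounded choice $\Omega(t,v)$ on unit vectors. Extend this choice homogeneously. By (2), Theorem 2 applies to $V=|v|^p$ with rate $\lambda'$. Let $\lambda'\uparrow\lambda$.

**(b) implies (a).** Fix $t$ and a unit vector $v\in T_xM$. Let $\gamma(s)=\exp_x(sv)$, and identify tangent spaces along $\gamma$ by parallel transport. For small $s>0$ and $y=\gamma(s)$, the function $c=d^p$ is smooth near $(x,y)$.

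Let $(X,Y)$ be an optimal coupling of $\delta_xP_{t,t+h}$ and $\delta_yP_{t,t+h}$. Outside an event of probability $O(h^2)$, the points $X$ and $Y$ lie in small fixed normal balls about $x$ and $y$. Let $U,U'$ be their normal coordinates, set to zero on the exceptional event. The usual short-time estimates give

$$\mathbb EU=hb(x)+o(h),\qquad\mathbb E\,U\otimes U=h\,\sigma\sigma^*(x)+o(h),\qquad\mathbb E|U|^3=o(h),$$

and likewise for $U'$.

Along a subsequence $h\to0$, the matrix $h^{-1}\mathbb E\,U\otimes U'$ converges. Since the joint second-moment matrix is positive semidefinite, the limit has the form $\sigma(x)B\sigma(y)^*$ with $\|B\|_{\rm op}\le1$.

Expand $c$ to second order in the inequality $\mathbb Ec(X,Y)\le e^{-p\lambda h}s^p$. The exceptional event can be discarded because $c\ge0$. The term of order $h$ is affine in $B$, and the operator-norm unit ball is the convex hull of $O(m)$. Hence there is $O_s\in O(m)$ such that, with $u_i=\sigma_i(x)$ and $w_i=(\sigma(y)O_s)_i$,

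$$ps^{p-1}\langle b(y)-b(x),v\rangle+\tfrac12\sum_i\operatorname{Hess}c\,[(u_i,w_i),(u_i,w_i)]\le-p\lambda s^p.\tag{5}$$

The second variation formula gives

$$\operatorname{Hess}c\,[(u,w),(u,w)]=p(p-1)s^{p-2}\langle w-u,v\rangle^2+ps^{p-1}\int_0^s\big(|J'|^2-R(J,\dot\gamma,\dot\gamma,J)\big).$$

Here $J$ is the Jacobi field whose end values are the components $u^\perp,w^\perp$ normal to $v$. We have $\int|J'|^2\ge|w^\perp-u^\perp|^2/s$. For bounded $u,w$ we also have $J=u^\perp+O(|w^\perp-u^\perp|+s^2)$.

Put

$$Q=I+(p-2)v\otimes v,\qquad Z(s)=Q^{1/2}\sigma(\gamma(s)),\qquad E_s=|Z(s)O_s-Z(0)|,$$

using the Hilbert–Schmidt norm. Dividing (5) by $ps^p$ yields, as $s\to0$,

$$\langle\nabla_vb,v\rangle-\tfrac12\sum_iR(\sigma_i,v,v,\sigma_i)+\frac{E_s^2}{2s^2}\le-\lambda+O(E_s)+o(1).\tag{6}$$

Since $E_s$ is bounded, (6) forces $E_s=O(s)$.

The orbit $Z(0)O(m)$ is a compact submanifold whose tangent space at $Z(0)$ is $Z(0)\mathfrak{so}(m)$, whatever the rank of $Z(0)$. Consequently

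$$E_s\ge\operatorname{dist}\big(Z(s),Z(0)O(m)\big)=s\min_\Omega|Z'(0)+Z(0)\Omega|+o(s).$$

Finally,

$$|Z'(0)+Z(0)\Omega|^2=\sum_i\big(|\eta_i|^2+(p-2)\langle\eta_i,v\rangle^2\big).$$

Letting $s\to0$ in (6) gives $\kappa_p(t,v)\ge\lambda$.

**The case $p=\infty$.** Condition (a) gives (b) for every finite $p$, and hence for $p=\infty$. Conversely, (b) for $p=\infty$ gives (b) for Dirac masses and every finite $p$. The proof of necessity used only Dirac masses. ∎

### A closed formula and an example

Suppose $\sigma(x)$ is onto, and regard $Z$ as a map onto the range of $Q$. Let $A=ZZ^*$. The minimizing matrix $Z'+Z\Omega$ is orthogonal to $Z\mathfrak{so}(m)$, so it equals $SZ$ with $S$ symmetric and $SA+AS=A'$. In an eigenbasis of $A$, with eigenvalues $\alpha_j$, this gives

$$\kappa_p=-\langle\nabla_vb,v\rangle+\tfrac12\sum_iR(\sigma_i,v,v,\sigma_i)-\tfrac14\sum_{j,k}\frac{(A'_{jk})^2}{\alpha_j+\alpha_k}.\tag{7}$$

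For $p=1$ this is Veysseire's formula. For $L=\frac12(\Delta-\nabla f\cdot\nabla)$ it gives $\kappa_p=\frac12\operatorname{Ric}_f(v,v)$ for all $p$.

Wu's controlled system on $S^2$ has $b=\frac{3k}4\nabla z$ and $\sigma\sigma^*=k(1+\varepsilon-z)I$, where $z=x_\star^\top x$. By (7),

$$\min_{|v|=1}\kappa_p=\frac k4+\frac{k\varepsilon}2+\frac{k(1+z)}8\Big(2-\frac{p(1-z)}{1+\varepsilon-z}\Big).$$

So his rate $k/4+k\varepsilon/2$ is exactly optimal for $1\le p\le2$. For $2\le p<\infty$, the optimal rate tends to $k(3-p)/4$ as $\varepsilon\to0$. This limit is positive precisely when $p<3$.

## 4. Proof of Theorem 3

### 4.1 Part (i)

Fix a time. We have $\kappa_1\ge\lambda$. By compactness, finitely many matrices $\Omega$ suffice to achieve $\kappa_1(t,v;\Omega)>\lambda/2$ for all unit $v$.

Lift the coefficients to the universal cover, and let $\gamma$ be a minimizing unit-speed geodesic there, of length $\ell\ge2$. Choose a step function $\Omega(s)$ achieving this inequality along $\gamma$, and solve $O'=\Omega O$ with $O(0)=I$. The normal parts $J_i$ of the fields $(\sigma O)_i$ satisfy

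$$\sum_i\big(|J_i'|^2-R(J_i,\dot\gamma,\dot\gamma,J_i)\big)\le-\lambda-2\frac d{ds}\langle b,\dot\gamma\rangle.$$

The fields $b,J_i,J_i'$ are uniformly bounded. Cut off the $J_i$ on the first and last unit intervals. Nonnegativity of the index form gives $0\le-\lambda\ell+C$, with $C$ independent of $\gamma$. So the universal cover is compact. ∎

### 4.2 Four lemmas

Write $II$ for the second fundamental form of a boundary, with the sign for which Euclidean balls have $II>0$. Call a compact connected manifold **good** if it has a pair $(g,f)$ with $\operatorname{Ric}_f>0$ and $II>0$. The boundary may be empty. We will build $M$ handle by handle, keeping it good.

In dimension $q+1$, let $\tilde g=e^{2u}g$ and $\tilde f=f+(q-1)u$. The Hessians of $u$ cancel in the standard conformal change formulas, leaving

$$\widetilde{\operatorname{Ric}}_{\tilde f}=\operatorname{Ric}_f-(\Delta u)g-(q-1)du^2-du\otimes df-df\otimes du+\langle du,df\rangle g.$$

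In particular,

$$\widetilde{\operatorname{Ric}}_{\tilde f}\ge\operatorname{Ric}_f-(\Delta u+3|df||du|)g-(q-1)du^2,\qquad\widetilde{II}=e^u\big(II+(\partial_\nu u)g\big),\tag{8}$$

where $\nu$ is the outward normal.

The first lemma is a weighted analogue of Ehrlich's deformation [Eh].

**Lemma 2.** *Let $W$ be compact and connected, of dimension at least two. If $\operatorname{Ric}_f\ge0$, $II\ge0$, and $\operatorname{Ric}_f>0$ somewhere, then $W$ is good.*

*Proof.* Take an interior open ball $B$ with $\operatorname{Ric}_f>0$ on $\bar B$. Take a Morse function $\phi$ with $\partial_\nu\phi>0$. After a diffeomorphism supported in the interior, all its critical points lie in $B$.

Put $u=-\epsilon e^{-\Lambda\phi}$. Outside $B$, (8) gives

$$\widetilde{\operatorname{Ric}}_{\tilde f}\ge\big[\epsilon e^{-\Lambda\phi}(\Lambda^2|d\phi|^2-C\Lambda)-O_\Lambda(\epsilon^2)\big]g.$$

This is positive if $\Lambda$ is large and then $\epsilon$ is small. Positivity on $\bar B$ persists for small $\epsilon$. Also $\partial_\nu u>0$, so $\widetilde{II}>0$. ∎

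Let $C^q(a,H)$ denote the cylinder $ds^2+a^2g_{S^q}$ with potential $Hs+\text{const}$. The next lemma is a variant of constructions in [RT] and [Li].

**Lemma 3 (necks and caps).** *Let $H\ge0$.*

*(a) If $q\ge2$ and $a_0,a_1>0$, then $C^q(a_0,H)$ can be continued, in the direction of increasing $s$, to $C^q(a_1,H+1)$ with $\operatorname{Ric}_f\ge0$.*

*(b) For $q\ge1$ there is $\beta_q>0$ such that, if $aH\le\beta_q$, then $C^q(a,H)$ can be closed in that direction by a disc $D^{q+1}$. The disc has $\operatorname{Ric}_f\ge0$, with strict inequality near its centre.*

*Both constructions are rotationally symmetric.*

*Proof.* For $ds^2+\psi(s)^2g_{S^q}$ and $f=f(s)$, the eigenvalues of $\operatorname{Ric}_f$ are

$$f''-q\frac{\psi''}\psi,\qquad-\frac{\psi''}\psi+(q-1)\frac{1-\psi'^2}{\psi^2}+f'\frac{\psi'}\psi.$$

(a) Take $\psi=\bar\psi(s/\ell)$ and $f'=H+\theta(s/\ell)$. Here $\bar\psi>0$ goes from $a_0$ to $a_1$, and $\theta$ is nondecreasing from $0$ to $1$. Both are constant near the ends of $[0,1]$, and $\theta'>0$ on $\operatorname{supp}\bar\psi'$. The first eigenvalue is $\theta'/\ell+O(\ell^{-2})$ on that support and $\theta'/\ell$ elsewhere. The second is $(q-1)/\psi^2+O(1/\ell)$. Take $\ell$ large.

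(b) Choose $\psi$ constant for $s\le0$, with $\psi''<0$ on $(0,s_1)$, with $-\psi''$ increasing on some $(0,s_0]$, and with $\psi=\sin(s_1-s)$ near $s_1$. Rescale so that the constant is $1$. Then $|\psi'|\le1$.

Put $f'=H\theta$, where $\theta=1$ for $s\le s_0$ and $\theta=0$ near $s_1$. On $(0,s_0]$ we have $f''=0$ and $|\psi'|\le s_0|\psi''|$, so both eigenvalues are nonnegative if $Hs_0\le1$. On $[s_0,s_1)$, the function $-\psi''/\psi$ has a positive lower bound, and the terms containing $f$ are $O(H)$. This handles $a=1$ and small $H$. Scaling gives the general case. ∎

The next lemma opens a cylindrical end at a point. Local necks of a related kind appear in [RT]. The conformal factor used here is modelled on the five-brane throat of [CHS].

**Lemma 4 (opening an end).** *Suppose the dimension is $q+1\ge3$ and $\operatorname{Ric}_f>0$ at a point $o$. One can change $(g,f)$ in an arbitrarily small punctured ball about $o$, keeping $\operatorname{Ric}_f\ge0$ there, so that the puncture becomes an end $C^q(a,H)$, $s\to\infty$, for some $a,H>0$.*

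*Every isometry of $g$ fixing $o$ preserves the new metric, whether or not it preserves $f$.*

*Proof.* In polar coordinates, $g=dt^2+t^2k_t$, where $k_t$ is smooth up to $t=0$ and $k_0=g_{S^q}$. Choose $t_0$ so small that $\operatorname{Ric}_f>0$ and $\Delta t\ge q/t-1$ for $t\le t_0$. Let $\Lambda=1+3\sup_{t\le t_0}|df|$, and set

$$U=1+\epsilon\chi(t)\int_t^{t_0}r^{-q}e^{\Lambda r}\,dr,\qquad u=\frac{\log U}{q-1}.$$

Here $\chi$ is a cutoff equal to $1$ for $t\le t_0/3$ and to $0$ for $t\ge2t_0/3$. Make the conformal change (8), and fix $\epsilon$ so small that positivity persists for $t_0/3\le t\le t_0$.

For $t\le t_0/3$ we have $U'<0$ and

$$\Delta U=U'(\Lambda+\Delta t-q/t)\le-(\Lambda-1)|U'|.$$

Hence $-\Delta u\ge(\Lambda-1)|du|+(q-1)|du|^2$, and (8) gives

$$\widetilde{\operatorname{Ric}}_{\tilde f}\ge(q-1)u'^2(g-dt^2).\tag{9}$$

Expanding the exponential in the integral gives

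$$t^{q-1}U=\frac{\epsilon}{q-1}+O(t|\log t|),$$

and the same error bound holds after any number of applications of $t\partial_t$. Let $a=(\epsilon/(q-1))^{1/(q-1)}$, so that $te^u\to a$ and $tu'\to-1$. Define $s$ by $ds=-e^u\,dt$, and write $\tilde g=ds^2+\tilde k_s$. As $s\to\infty$,

$$\tilde k_s\to a^2g_{S^q},\qquad\tilde f-\frac{q-1}as\to\text{const},$$

with all derivatives. By (9), there is $c>0$ such that $\widetilde{\operatorname{Ric}}_{\tilde f}\ge c\,\tilde k_s$ for large $s$.

It remains to make the end exactly cylindrical. Choose a convex $\Theta$ with $\Theta=0$ on $(-\infty,0]$, $\Theta''>0$ on $[1,2]$, and $\Theta'=1$ on $[3,\infty)$. Add $\Theta(s-S)$ to $\tilde f$. Its Hessian is $\Theta''ds^2+\frac12\Theta'\partial_s\tilde k_s$, so nonnegativity persists for large $S$.

On $[S+1,S+2]$, use a fixed cutoff in $s-S$ to pass from $\tilde k_s$ to $a^2g_{S^q}$, and from $\tilde f$ to its affine asymptote. As $S\to\infty$, the resulting Bakry–Émery tensor on this interval converges uniformly to $\Theta''ds^2+(q-1)g_{S^q}>0$. Beyond $S+2$ it equals this expression, which is nonnegative. Beyond $S+3$ we have the required cylinder.

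All the changes to the metric commute with isometries fixing $o$. ∎

The last lemma extends Li's idea of an expanding cylinder [Li] to arbitrary good manifolds and arbitrary boundary metrics.

**Lemma 5 (prescribing the boundary locally).** *Let $W$ be good, let $h$ be any metric on $\partial W$, and let $Y\subset\partial W$ be a compact set on which $\operatorname{Ric}_h>0$. After adding a collar $[0,3]\times\partial W$, there is a pair $(g,f)$ with $\operatorname{Ric}_f>0$ and $II\ge0$ such that, near $\{3\}\times Y$,*

$$g=dr^2+c^2h,\qquad f=f(r),\qquad f',f''>0,$$

*for some constant $c>0$.*

*Proof.* Extend the given metric slightly past the boundary as $dr^2+g_r$, with $\partial_rg_r>0$ for $0\le r\le\epsilon<1$. Extend $f$ smoothly to the collar so that $f=0$ for $r\ge1$.

Let $Y'$ be the closure of an open neighbourhood of $Y$, with $\operatorname{Ric}_h>0$ on $Y'$. Choose a smooth $\zeta\ge0$ on $\partial W$ with zero set $Y'$. Choose $\omega$ with $\omega'>0$ on $[0,2)$ and $\omega=0$ on $[2,3]$. On the collar, use the metric $dr^2+\hat g_r$, where

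$$\hat g_r=(1-\chi(r))\,g_r+\chi(r)\,c^2e^{\omega(r)+r\zeta}h.$$

Here $\chi$ is nondecreasing, equals $0$ near $0$, and equals $1$ for $r\ge\epsilon$. Take $c$ so large that $c^2e^{\omega+r\zeta}h\ge g_r$ for $r\le\epsilon$. Then $\partial_r\hat g_r>0$ except on $[2,3]\times Y'$, where it vanishes. In particular $II\ge0$ at $r=3$.

Let $\Theta(r)$ be smooth, zero on $W$, with $\Theta',\Theta''>0$ for $r>0$. Then

$$\operatorname{Hess}\Theta=\Theta''dr^2+\tfrac12\Theta'\partial_r\hat g_r\ge0.$$

Its null vectors are the vectors over $W$ and the vectors tangent to the slices over $[2,3]\times Y'$. On the first kind, $\operatorname{Ric}_f$ is positive by hypothesis. On the second kind it equals $\operatorname{Ric}_h>0$, because $[2,3]\times Y'$ is the closure of an open set on which the metric is a product and $f=0$.

By compactness of the unit tangent bundle, $\operatorname{Ric}_f+N\operatorname{Hess}\Theta>0$ for large $N$. Use the potential $f+N\Theta$. ∎

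### 4.3 Attaching the handles

Let $M$ be simply connected. For $n=2,3$ it is a sphere, by the classification of surfaces and Perelman's theorem. Assume $n\ge5$. Then $M$ has a handle decomposition with one 0-handle, one $n$-handle, and all other handles of indices $2,\dots,n-2$, attached in increasing order. This follows from rearrangement and handle trading [Mi, Theorems 4.8 and 8.1], applied from both ends of $M$ minus two discs.

We use the following standard description of a $k$-handle, with $q=n-k$. A neighbourhood of the framed attaching sphere is $S^{k-1}$ times a $(q+1)$-dimensional half-ball. Remove it, and glue in $D^k\times S^q_+$ along $S^{k-1}\times S^q_+$, where $S^q_+$ is a closed hemisphere.

**Step 1: the union of the 0-handle and the 2-handles is good.** Suppose there are $j$ two-handles, and put $q=n-2\ge3$.

On the round sphere $S^{n-1}$ with $f=0$, apply Lemma 4 in $j+1$ disjoint congruent balls centred on the equator. Keep the half on one side of the equator. Its boundary is totally geodesic, being fixed by a reflection.

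Choose $\rho>0$ with $\rho(H+1)\le\beta_1$, and take the product with a circle of radius $\rho$. The result has $\operatorname{Ric}_f\ge0$ and $j+1$ ends

$$[S,\infty)\times S^1(\rho)\times S^q_+(a),$$

on which the potential has slope $H$. By Lemma 3(a), we can change $(a,H)$ to $(a_1,H+1)$, with $a_1>0$ as small as we like.

Lemma 3(b) provides a disc $D^2$ closing $C^1(\rho,H+1)$, and this disc does not depend on $a_1$. Closing an end by the product $D^2\times S^q_+(a_1)$ attaches a 2-handle with the product framing.

We also need the other framing. Let $J$ generate the rotations of a coordinate 2-plane orthogonal to the pole of $S^q_+$. Let $\theta$ be the angle on $D^2$. Take a one-form $\alpha=\omega\,d\theta$, where $\omega$ is radial, equals $0$ near the centre, and equals $1$ near the boundary. Arrange that $\operatorname{supp}d\alpha$ lies where the disc has $\operatorname{Ric}_f>0$. On $D^2\times S^q$, with $z\in S^q\subset\mathbb R^{q+1}$, use the connection metric

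$$g_{D^2}+a_1^2\,|dz+\alpha\,Jz|^2$$

and the potential pulled back from $D^2$.

Outside $\operatorname{supp}d\alpha$ this metric is locally a product, so $\operatorname{Ric}_f\ge0$. On $\operatorname{supp}d\alpha$, use the formulas for a Riemannian submersion with totally geodesic fibres [Be, 9.70]. In orthonormal frames, the blocks of $\operatorname{Ric}_f$ are as follows.

- The horizontal block is $\operatorname{Ric}_f^{D^2}+O(a_1^2)$.
- The vertical block is $(q-1)a_1^{-2}I+O(a_1^2)$.
- The mixed block, including the contribution of $\operatorname{Hess}f$, is $O(a_1)$.

So $\operatorname{Ric}_f>0$ there for small $a_1$. Reflection in the equator of $S^q$ is still an isometry, so $D^2\times\partial S^q_+$ is totally geodesic.

Near $\partial D^2$, the substitution $z'=e^{\theta J}z$ makes the metric a product. Gluing in this coordinate changes the framing by the loop $e^{\theta J}$, which generates $\pi_1SO(q)=\mathbb Z/2$.

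By Lemma 2, we therefore obtain a good manifold by attaching 2-handles to $S^1\times D^{n-1}$ along $j+1$ circles $S^1\times\{\text{point}\}$, with arbitrary framings. The first handle turns $S^1\times D^{n-1}$ into $D^n$. The others are attached along a $j$-component link of circles in $S^{n-1}$. All such links are isotopic, since $n-1\ge4$. Every union of a 0-handle and $j$ two-handles thus arises in this way.

**Step 2: handles of index $3\le k\le n-2$ preserve goodness.** Let $W$ be good and put $q=n-k\ge2$. Choose a metric $h$ on $\partial W$ that, on the attaching region $S^{k-1}\times D^q$, is the product of a round sphere and a round hemisphere. It has positive Ricci curvature along $Y=S^{k-1}\times\{0\}$. Apply Lemma 5.

Near the attaching sphere, the manifold is now the product of $S^{k-1}(c)$ with the half $\{r\le3\}$ of a neighbourhood of $o=(3,0)$ in $\mathbb R\times S^q(c)$. Extend $f(r)$ smoothly past $r=3$. This last factor has $\operatorname{Ric}_f>0$ near $o$, because $f''>0$ and $q\ge2$.

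Open an end at $o$ by Lemma 4, and keep the same half. The reflection $r\mapsto6-r$ preserves the new metric, so the modified part of the boundary is totally geodesic. We obtain an end

$$[S,\infty)\times S^{k-1}(c)\times S^q_+(a)$$

with a potential of slope $H$.

Since $k-1\ge2$, Lemma 3(a) shrinks the $S^{k-1}$ factor to a radius $\rho$ with $\rho(H+1)\le\beta_{k-1}$. Lemma 3(b) then closes the end by $D^k\times S^q_+(a)$. This attaches the handle with its prescribed framing, and keeps $\operatorname{Ric}_f\ge0$ and $II\ge0$. The result is good by Lemma 2.

**Step 3: the top handle.** Let $h$ be the round metric transported to $\partial W$ by the attaching diffeomorphism. Apply Lemma 5 with $Y=\partial W$. Prolong the resulting cylinder, continuing $f(r)$ convexly until it is affine. Close it by Lemma 3(a) and (b). Lemma 2 now gives $\operatorname{Ric}_f>0$ on $M$.

**Step 4: the diffusion.** Constant rescaling of $g$ leaves the tensor $\operatorname{Ric}_f$ unchanged, so we may assume $\operatorname{Ric}_f\ge2g$. Add a constant to $f$ so that $e^{-f}\mathrm{vol}_g$ is a probability measure. By Moser's theorem [Mo], any two smooth positive probability densities on $M$ are related by a diffeomorphism. We may therefore assume $e^{-f}\mathrm{vol}_g=\pi$.

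The generator $\frac12(\Delta-\nabla f\cdot\nabla)$ is elliptic and $\pi$-reversible. It has the form of Section 1: take for the $\sigma_i$ local orthonormal frames multiplied by cutoffs whose squares sum to one. By (7), $\kappa_p\ge1$ for every $p$, and Theorem 1 completes the proof. ∎
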